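\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\bu}{\mathbf u}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bJ}{\mathbf J}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
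\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Time evolution of infinite quantum gases\\ with hard cores and singular interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the infinite volume time evolution of Bose and Fermi gases in $\R^d$ in equilibrium, in every dimension, for every chemical potential and at every temperature, including zero. The pair potential is superstable and rapidly decreasing. It need only be measurable, it may have a hard core, and it may diverge like a power at the core. Hard spheres, square wells and screened Coulomb potentials are included. We show that the GNS representation of any limit of finite volume equilibrium states carries a $W^*$-dynamical system, for which the limit is a KMS state or a ground state, and whose correlation functions are the limits of the finite volume ones. In particular, the Hilbert space reconstructed from the time dependent Green's functions is generated by the observables at time zero. The proof adapts the cross property of Grundling and Neeb, and their use of the spectrum condition to compare commuting generators. Its main step shows that, in states close to equilibrium, the high energy part of a bounded portion of the gas can be recovered by a bounded local operator, with an error of arbitrarily high order.
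\end{abstract}

\tableofcontents

\section{Introduction}

This paper applies ideas from the theory of singular actions on $C^*$-algebras to an old existence problem of quantum statistical mechanics. Consider bosons or fermions in $\R^d$ with the Hamiltonian
\[
H=\sum_i(-\Delta_i-\mu)+\sum_{i<j}V(z_i-z_j).
\]
In a bounded container it defines a time evolution and Gibbs states. In infinite volume neither the velocities nor the local particle numbers are bounded, and one does not expect a strongly continuous action of $\R$ on the quasi-local algebra $\cA$ (cf.~\cite[Sect.~6.3]{BR97}). One does expect that each thermodynamic limit $\omega$ of Gibbs states comes with a time evolution of the von Neumann algebra $\pi_\omega(\cA)''$, for which it is a KMS state.

The traditional substitute is due to Ruelle, who took the limit of the time dependent Green's functions of dilute gases (\cite{Ru71}). Park obtained limit points of these functions for superstable Bose gases (\cite{Pa85}). From such limits one reconstructs a Hilbert space with a unitary group (\cite[Thm.~6.3.27]{BR97}). That space could be larger than the GNS space of $\omega$, in which case the observables at time $t$ would not be determined by those at time zero. The problem is to exclude this. We refer to \cite[Sect.~6.3.4]{BR97}, and for recent accounts to \cite{Sie24,DLL25}.

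For classical gases, equilibrium dynamics was constructed in the 1970s (\cite{Si74,La75,MPP75}), and for hard spheres this was done by Alexander (\cite{Al76}). In the quantum case, Deuchert, Lampart and Lemm solved the problem for bosons on a lattice (\cite{DLL25}). For fermions in the continuum there is a dynamics if the interaction has an ultraviolet cutoff (\cite{NT90,GNRS20,HLS24}), and a Lieb--Robinson bound for continuum fermions in one dimension has just appeared (\cite{LLS26}). Buchholz (\cite{Bu18}) and Siebert (\cite{Sie24}) found enlarged $C^*$-algebras on Fock space which are invariant under the dynamics of continuous pair potentials. In \cite{Sie24} the convergence of Green's functions is identified as the missing step towards KMS states. We know of no earlier solution of the problem in dimension $d\geq2$ for hard spheres, or for any potential with a jump or a singularity.

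The idea which we borrow comes from the work of Grundling and Neeb on singular actions (\cite{GrN14,GrN18}). Orbit maps which are not norm continuous may become so after multiplication with a function of the energy. Representations where this happens are called \emph{cross representations}. Two observations of \cite{GrN18} concern this property. First, if a generator is a sum of two commuting positive operators, then its resolvent controls each summand (\cite[Lemma~4.2, Thm.~4.4]{GrN18}). Second, the property survives suitable relatively bounded perturbations (\cite[Sect.~3.2]{GrN18}). We combine quantitative versions of both. We cut the gas into a bounded portion and a remainder, so that the generator becomes a sum of two commuting operators, up to a relatively small perturbation. The spectrum condition for the remainder then controls the energy of the bounded portion. At positive temperature the spectrum condition fails, but the KMS condition makes the failure exponentially small.

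In this way we solve the problem for all rapidly decreasing superstable potentials with at most a power singularity at the core, without any condition on density or temperature (Theorem~\ref{main}). To see the difficulty, suppose one tries to truncate the local energies and apply the Lieb--Robinson bound, as is done for lattice bosons in \cite{KVS24,DLL25}. A wave function of hard spheres has a kink at every contact, so its momentum distribution has a power tail. The truncation error then decays with a fixed small power of the cutoff, and it has to be summed over a light cone whose volume grows with a larger power. Thus the high energy components cannot be discarded. We show instead that they are \emph{determined} by the nearby low energy components, up to errors of arbitrarily high order (Theorem~\ref{reconstruct}).

Several of our tools are adapted from elsewhere. The cut is a version of geometric localization in Fock space (\cite{DG99}) and of the IMS formula (\cite{CFKS87}). It keeps clusters of nearly touching particles together, in the spirit of Sinai's cluster dynamics (\cite{Si74}). The elimination of high energies order by order is modelled on the Schrieffer--Wolff method (cf.~\cite{BDL11}). Our a priori bounds are related to the energy--entropy inequalities (\cite[Thm.~5.3.15]{BR97}), to Agmon's method (\cite{Ag82}), and to the superstability estimates of \cite{Ru70,Pa85}. We prove all of these in the form in which we need them.

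The paper is organized as follows. In Section~\ref{sec:basic} we introduce the gas and the seminorms in which errors are measured, and we state the main theorem. In Section~\ref{sec:apriori} we derive a comparison of commuting generators from the approximate spectrum condition (Proposition~\ref{compare}). We also show that high densities and long chains of nearly touching particles are improbable (Propositions~\ref{numbers} and~\ref{chains}). The cut is constructed in Section~\ref{sec:cut}, and the reconstruction of the high energy part follows in Section~\ref{sec:rec}. In Section~\ref{sec:dyn} we use it to replace $H$ by a sum of bounded local terms. We then prove a cross property which is uniform in the volume (Proposition~\ref{cross}) and pass to the limit. We end with examples and some open problems.

\section{Basic concepts and notation}\label{sec:basic}

By a \emph{cube} we mean a half-open cube in $\R^d$ with vertices in $\Z^d$ and sides parallel to the axes. For boundary conditions and Sobolev spaces we use its interior. We put $Q_u=u+[0,1)^d$ for $u\in\Z^d$. A \emph{configuration} is a finite tuple $Z=(z_1,\dots,z_n)$ of points, and $(Y,X)$ denotes concatenation. We write $N_\Gamma$ for the number of points in $\Gamma$, and $N_u:=N_{Q_u}$. The operators $\nabla$ and $\Delta$ act on all points, and $\nabla_\Gamma$ consists of the components of $\nabla$ which belong to points in $\Gamma$.

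\begin{defn}\label{potential}
We fix $\mu\in\R$, a core radius $r_0\geq0$, and an even measurable function $V:\R^d\to\R\cup\{+\infty\}$ with $V(z)=+\infty$ for $|z|\leq r_0$. Put
\[
\Phi(Z):=\sum_{i<j}V(z_i-z_j),\qquad W(Y,X):=\sum_{y\in Y,\,x\in X}V(y-x).
\]
We assume:
\begin{itemize}
\item[(V1)] There is an integer $s_0\geq0$ such that, for every $m$,
\[ |V(z)|\leq C_m(|z|-r_0)^{-s_0}(1+|z|)^{-m}\quad\mbox{for}\quad |z|>r_0. \]
\item[(V2)] (Superstability) There are $a_0,b_0>0$ with $\Phi\geq\sum_u(a_0N_u^2-b_0N_u)$.
\end{itemize}
A configuration is \emph{allowed} if $|z_i-z_j|>r_0$ for $i\neq j$. If $r_0=0$, almost every configuration is allowed.
\end{defn}

By (V2) the potential is bounded below, hence $V(z)\geq-C_m(1+|z|)^{-m}$ for every $m$.

We integrate over configurations with the measure $dZ$ given by $dz_1\cdots dz_n/n!$ on $n$-tuples. If $g\geq0$ is symmetric in $Y$ and in $X$, then
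\begin{equation}\label{split}
\iint g(Y,X)\,dY\,dX=\int\sum_{Y\sqcup X=Z}g(Y,X)\,dZ .
\end{equation}
The Fock space $\cF(\Lambda)$ consists of the square integrable functions of configurations in $\Lambda$ which are symmetric (bosons) or antisymmetric (fermions). Let $e$ be multiplication with the indicator of the allowed configurations. Elements of $\cH_\Lambda:=e\cF(\Lambda)$, or of $\cE\otimes\cH_\Lambda$ for an auxiliary Hilbert space $\cE$, are called \emph{allowed vectors}.

For a bounded open set $\Lambda$, let $H=H_\Lambda$ be the selfadjoint operator on $\cH_\Lambda$ with the closed form
\[
\int\big(|\nabla\psi|^2+(\Phi-\mu N_\Lambda)|\psi|^2\big)\,dZ ,
\]
whose domain consists of all $\psi$ with components in $H^1_0(\Lambda^n)$ for which the integral is finite. By (V2), $H_\Lambda$ dominates the free Dirichlet Hamiltonian $\sum_i(1-\Delta_i)$ up to an additive constant. Hence $e^{-\beta H}$ is of trace class for $\beta>0$. For cubes $\Gamma$ there is a fixed $C_0$ with
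\begin{equation}\label{free}
H_\Gamma+C_0|\Gamma|\geq\sum_i(1-\Delta_i),\qquad
\Tr e^{-\beta(H_\Gamma+C_0|\Gamma|)}\leq e^{C_\beta|\Gamma|}.
\end{equation}
We write $\alpha^\Lambda_t(A):=e^{itH}Ae^{-itH}$, and $\cD$ for the linear span of the eigenvectors of $H$. Each vector in $\cD$ has bounded particle number.

\begin{defn}\label{local}
For a cube $\Gamma\subseteq\Lambda$ we identify $\cF(\Lambda)$ with $\cF(\Gamma)\otimes\cF(\Lambda\setminus\Gamma)$ by listing the points in $\Gamma$ first. An operator $P$ from $\cF(\Lambda)$ to $\cE\otimes\cF(\Lambda)$ is \emph{localized in $\Gamma$} if $P=P_0\otimes\1$. We use the same symbol $P$ for all $\Lambda\supseteq\Gamma$. Let $\cA(\Gamma)$ be the von Neumann algebra of bounded operators on $\cF(\R^d)$ which are localized in $\Gamma$ and commute with $e$. Put $\cA_\loc:=\bigcup_\Gamma\cA(\Gamma)$, and let $\cA$ be its norm closure.
\end{defn}

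\begin{rem}\label{compress}
For $r_0=0$ this is the usual quasi-local field algebra. In general, let $A$ be bounded and localized in $\Gamma$, and let $\Gamma'$ contain the $r_0$-neighborhood of $\Gamma$. Let $e'$ be the indicator of the configurations whose part in $\Gamma'$ is allowed. Then $e'Ae'\in\cA(\Gamma')$, and this operator agrees with $eA$ on allowed vectors. Indeed, $e$ is the product of $e'$ and a function of the points outside $\Gamma$.
\end{rem}

\begin{defn}\label{seminorm}
An \emph{equilibrium state} in $\Lambda$ at inverse temperature $\beta\in(0,\infty]$ is given by the density matrix $e^{-\beta H}/\Tr e^{-\beta H}$ if $\beta<\infty$, and by any density matrix on the lowest eigenspace of $H$ if $\beta=\infty$. Write it as $\sum_kp_k|\psi_k\ra\la\psi_k|$, where $(\psi_k)$ is an orthonormal basis with $H\psi_k=E_k\psi_k$. On $\bigoplus_k\cH_\Lambda$, where operators act componentwise, put
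\[
\Omega:=(\sqrt{p_k}\,\psi_k)_k,\qquad L:=\bigoplus_k(H-E_k).
\]
For $E\geq1$ let $\cS_E$ be the set of vectors $S\Omega$, where $S$ is a contraction on $\cH_\Lambda$ with $\la\psi_l,S\psi_k\ra=0$ for $|E_l-E_k|>E$. All components of such a vector lie in $\cD$. Thus, for any linear map $B$ from $\cD$ to a Hilbert space, we can define
\[
\|B\|_E:=\sup\{\|B\xi\|\mid\xi\in\cS_E\}\in[0,\infty].
\]
\end{defn}

The set $\cS_E$ contains $\Omega$ and is invariant under $e^{itL}$. Bernstein's inequality, applied to the matrix elements of $\alpha_t^\Lambda(S)$, gives $\|[H,S]\|\leq E$. Therefore
\begin{equation}\label{bernstein}
L\cS_E\subseteq E\,\cS_E .
\end{equation}
For a pure ground state with energy $E_0$ we have $\|B\|_E=\|B\,\1(H\leq E_0+E)\|$, as one sees by taking $S$ of rank one. These are the seminorms in which the cross property is expressed in \cite[Sect.~3.1]{GrN18}.

\begin{thm}\label{main}
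Assume {\rm(V1)} and {\rm(V2)}. There are selfadjoint elements $H^{(\kappa)}\in\cA_\loc$, $\kappa\in\mathbb N$, depending only on $V$, $\mu$ and the statistics, with the following property.

Let $0<\beta\leq\infty$, let $\Lambda_n$ be bounded open sets which eventually contain every cube, and let $\omega_n$ be an equilibrium state in $\Lambda_n$ at inverse temperature $\beta$. Then a subsequence of $(\omega_n)$ converges in norm on each $\cA(\Gamma)$. Suppose that $\omega_n\to\omega$ pointwise on $\cA_\loc$. Let $(\pi,\cH_\omega,\Omega_\omega)$ be the GNS triple of $\omega$, and $\cM:=\pi(\cA)''$. Then there is a strongly continuous unitary group $U_t=e^{itH_\omega}$ on $\cH_\omega$, fixing $\Omega_\omega$, such that:
\begin{itemize}
\item[\rm(i)] $\alpha_t:={\rm Ad}\,U_t$ preserves $\cM$, and for $A\in\cA_\loc$ we have, in the strong operator topology,
\[ \alpha_t(\pi(A))=\lim_{\kappa\to\infty}\pi\big(e^{itH^{(\kappa)}}Ae^{-itH^{(\kappa)}}\big). \]
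\item[\rm(ii)] For $A_1,\dots,A_k\in\cA_\loc$ and $t_1,\dots,t_k\in\R$,
\[
\lim_{n\to\infty}\omega_n\big(\alpha^{\Lambda_n}_{t_1}(A_1)\cdots\alpha^{\Lambda_n}_{t_k}(A_k)\big)
=\big\la\Omega_\omega,\alpha_{t_1}(\pi(A_1))\cdots\alpha_{t_k}(\pi(A_k))\Omega_\omega\big\ra .
\]
\item[\rm(iii)] If $\beta<\infty$, then $\Omega_\omega$ defines a $\beta$-KMS state of $(\cM,\R,\alpha)$.
\item[\rm(iv)] If $\beta=\infty$, then $H_\omega\geq0$ and $U_t\in\cM$. Moreover, the cross condition
\[ \lim_{t\to0}\big\|\big(\alpha_t(\pi(A))-\pi(A)\big)e^{-H_\omega}\big\|=0 \]
holds for all $A\in\cA$.
\end{itemize}
\end{thm}

By (i) and (ii), the Hilbert space reconstructed from the limiting Green's functions is $\cH_\omega$. The proof is completed in Subsection~\ref{sec:limit}.

We use the following conventions. We fix $\beta_0\in(0,\infty)$ and consider equilibrium states with $\beta\geq\beta_0$. The large parameter is an integer $\kappa$, and
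\begin{equation}\label{parameters}
\delta:=\kappa^{-1},\qquad c_1:=s_0+3d+4,\qquad\lambda:=\kappa^{2c_1+2}.
\end{equation}
Constants, including those in $O(\cdot)$ and in ``$\kappa$ is large'', may depend on $V,\mu,\beta_0,E$ and on other parameters which are held fixed. They never depend on $\kappa$, on $\Lambda$, on the state, or on the position of a cube. A $\kappa$-dependent operator $B$ is \emph{negligible} if $\|B\|_E=O(\kappa^{-m})$ for all $m$ and $E$.

\section{The spectrum condition and a priori estimates}\label{sec:apriori}

\subsection{Comparison of commuting generators}

Let $B:\cD\to\cE\otimes\cH_\Lambda$ be an operator whose adjoint is defined on all vectors $\phi\otimes\psi_l$, and put
\[
\gamma(B):=\sup_{\|\phi\|=1}\sum_lp_l\|B^*(\phi\otimes\psi_l)\|^2\leq\|B\|^2 .
\]
The next lemma is our substitute for the spectrum condition.

\begin{lem}\label{spec}
Let $K\geq0$ be a selfadjoint operator on $\cE$ with an orthonormal eigenbasis $(\phi_j)$, and let $f\geq0$ be a function. Then, for $\xi\in\cS_E$,
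\[
\big\la B\xi,\,f(K)\,\1(L<0)\,e^{-\beta_0L}B\xi\big\ra\leq\gamma(B)\Tr f(K).
\]
\end{lem}

\begin{proof}
If $E_l<E_k$, then $p_ke^{\beta_0(E_k-E_l)}\leq p_l$. For $\xi=S\Omega$ and $K\phi_j=K_j\phi_j$, the left hand side is therefore at most
$\sum_{j,l,k}f(K_j)\,p_l\,|\la S^*B^*(\phi_j\otimes\psi_l),\psi_k\ra|^2$. Now sum over $k$ first.
\end{proof}

If $B\cD$ lies in the domain of $K+H=K\otimes\1+\1\otimes H$, we write
\[ \partial_KB:=(K+H)B-BH\quad\mbox{on}\quad\cD. \]
The following proposition plays the role of \cite[Lemma~4.2]{GrN18}.

\begin{prop}\label{compare}
If $B$ is bounded, $K\geq4E$ and $\Tr e^{-\beta_0K/4}<\infty$, then
\[
\|KB\|_E\leq4\|\partial_KB\|_E+C\|B\|\big(\Tr e^{-\beta_0K/4}\big)^{1/2},
\]
where $C$ depends only on $\beta_0$.
\end{prop}

\begin{proof}
On the joint spectral subspace where $L\geq-K/2$ we have $K\leq2(K+L)$. On its complement $L<0$ and $K^2\leq Ce^{-\beta_0K/4}e^{-\beta_0L}$. Moreover $(K+L)B\xi=(\partial_KB)\xi+BL\xi$. Lemma~\ref{spec} and \eqref{bernstein} thus give
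\[
\|KB\|_E\leq2\|\partial_KB\|_E+2E\|B\|_E+C\|B\|\big(\Tr e^{-\beta_0K/4}\big)^{1/2}.
\]
We may assume that the right hand side is finite. The claim follows from $2E\|B\|_E\leq\frac12\|KB\|_E$.
\end{proof}

We also need a version for quadratic forms. Choose translates $\chi_u\geq0$ of a smooth function, with $\supp\chi_u\subset u+(-1,1)^d$ and $\sum_u\chi_u^2=1$. For $\bu=(u_1,\dots,u_n)$ put $\chi_\bu(Y):=\prod_i\chi_{u_i}(y_i)$. Let
\[ F(Y,X)=\chi_\bu(Y)\,G(Y,X), \]
where $G$ is real, Lipschitz and symmetric in $X$, and where $G$ and $\nabla G$ are bounded by a polynomial in the number of points. Define
\[
(a_F\psi)(Y,X):=F(Y,X)\psi(Y,X).
\]
Here $\cE$ is the $L^2$-space of $\prod_i(u_i+(-1,1)^d)$ for Lebesgue measure, and $\psi$ is extended by zero outside $\Lambda$. Then $a_F^*a_F$ is multiplication with $\sum_YF(Y,Z\setminus Y)^2$, the sum running over the ordered $n$-tuples taken from $Z$. If $|G(Y,X)|\leq G_0(X)$ and $\Gamma=\bigcup_i(u_i+(-1,1)^d)$, the Cauchy--Schwarz inequality for such sums gives
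\begin{equation}\label{gamma}
\gamma(a_F)\leq\|(N_\Gamma+n)^{n/2}G_0\,\Omega\|^2 .
\end{equation}

\begin{lem}\label{removal}
For $\xi\in\cS_E$ and $\ell\geq0$,
\begin{align*}
&\tfrac12\|\nabla_Ya_F\xi\|^2+\big\la a_F\xi,(\Phi(Y)+W(Y,X))a_F\xi\big\ra\\
&\qquad\leq(\ell+n|\mu|)\|a_F\xi\|^2+\Re\la a_F\xi,a_FL\xi\ra+\|a_{|\nabla F|}\xi\|^2+C_ne^{-\beta_0\ell}\gamma(a_F).
\end{align*}
\end{lem}

\begin{proof}
Let $K=-\Delta_Y$ on $\cE$, with Dirichlet conditions. For $\psi\in\cD$, the vector $a_F^*a_F\psi$ is in the form domain of $H$. As $V$ is bounded below, $a_F\psi$ is in the form domain of $K+H$. From
\[ |\nabla(F\psi)|^2=\Re\big(\nabla(F^2\bar\psi)\cdot\nabla\psi\big)+|\nabla F|^2|\psi|^2 \]
we obtain, component by component and in the sense of forms,
\[
\big\la a_F\xi,(K+L+\Phi(Y)+W-n\mu)a_F\xi\big\ra=\Re\la a_F\xi,a_FL\xi\ra+\|a_{|\nabla F|}\xi\|^2 .
\]
Now use
$K/2+L\geq-\ell-\beta_0^{-1}e^{-\beta_0\ell}e^{-\beta_0K/2}\1(L<0)e^{-\beta_0L}$
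and Lemma~\ref{spec}.
\end{proof}

\subsection{Particle numbers}

For a cube $\Gamma$ put $N^*_\Gamma(Z):=\sum_i(1+\dist(z_i,\Gamma))^{-d-1}$, so that $N_\Gamma\leq N_\Gamma^*$.

\begin{prop}\label{numbers}
For every integer $m\geq0$ and every cube $\Gamma$,
\[
\|(N_\Gamma^*)^m\|_E\leq C_m|\Gamma|^m\quad\mbox{and}\quad\|N_\Gamma^m\nabla_\Gamma\|_E\leq C_m|\Gamma|^{m+1}.
\]
\end{prop}

\begin{proof}
Fix $u_0\in\Z^d$ and $0<\eta\leq1$. Put
\[
w_u:=(1+\eta|u-u_0|)^{-d-1},\qquad w:=\sum_uw_u\chi_u^2,\qquad N_w(Z):=\sum_iw(z_i).
\]
Uniformly in $\eta$, the function $w$ is comparable to $w_u$ on $Q_u$, and $|\nabla w|\leq Cw$. For $z\in Q_u$ and $z'\in Q_{u'}$ we also have
\[ |w(z)-w(z')|\leq C\eta(1+|u-u'|)^{d+1}\sqrt{w_uw_{u'}}. \]
For allowed $Z$, condition (V2) gives
\[
\sum_{i\neq j}\min\{w(z_i),w(z_j)\}V(z_i-z_j)=2\int_0^\infty\Phi(Z\cap\{w>t\})\,dt\geq c\sum_uw_uN_u^2-CN_w .
\]
Replacing the minimum by $w(z_i)$ lowers the left hand side by at most
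\[
C\eta\sum_{u,u'}(1+|u-u'|)^{-d-1}\sqrt{w_uw_{u'}}N_uN_{u'}\leq C'\eta\sum_uw_uN_u^2 .
\]
Fix $\eta$ with $C'\eta\leq c/2$. As $\sum_uw_u<\infty$, we get, with new constants,
\begin{equation}\label{weighted}
\sum_{i\neq j}w(z_i)V(z_i-z_j)\geq cN_w^2-CN_w .
\end{equation}

Let $G:=(1+N_w)^m$, as a function of the whole configuration. Then $|\nabla G|\leq C_mG$ and $G(y,X)\leq2^mG(X)$. Apply Lemma~\ref{removal} with $n=1$, $\ell=0$ and $F=\chi_u(y)G(y,X)$, multiply by $w_u$, and sum over $u$. The terms containing $L$ add up to $\Re\la GN_w^{1/2}\xi,GN_w^{1/2}L\xi\ra$. By \eqref{bernstein}, \eqref{gamma} and \eqref{weighted} we obtain
\[
\Big\|G\,\Big(\sum_iw(z_i)|\nabla_i\xi|^2\Big)^{1/2}\Big\|^2+\|(1+N_w)^{m+1}\xi\|^2\leq C_m\|(1+N_w)^{m+1/2}\|_E^2 .
\]
The number $M:=\|(1+N_w)^{m+1}\|_E^2$ is finite, because $N_\Lambda$ commutes with $H$, $N_\Lambda\leq H+C_\Lambda$, and the state has all energy moments. By H\"older's inequality the right hand side is at most $C_mM^{(2m+1)/(2m+2)}$. Hence $M$, and with it the whole left hand side, is bounded by a constant.

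If $u_0\in\Gamma$, then $w\geq c|\Gamma|^{-2}$ on $\Gamma$. So we have $\|N_{u_0}^m\|_E\leq C_m$ for all $u_0$, and $\|N_{u_0}^m\nabla_\Gamma\|_E\leq C_m|\Gamma|$ for $u_0\in\Gamma$. Minkowski's inequality finishes the proof.
\end{proof}

In particular, if $\Gamma$ has side $O(\kappa)$, then for each $j$ the operators
\begin{equation}\label{crowded}
N_\Gamma^j\,\1(N_\Gamma>\kappa^{d+1})\quad\mbox{and}\quad N_\Gamma^j\,\1(N_\Gamma>\kappa^{d+1})\nabla_\Gamma\quad\mbox{are negligible.}
\end{equation}

\subsection{Chains of nearly touching particles}

For $\nu\geq1$, let $\fB(\Gamma,\nu)$ be the set of configurations containing a sequence of points in $\Gamma$ whose steps have length at most $r_0+\nu\delta$, and whose endpoints are at least $\kappa/\nu$ apart. If $\kappa$ is large and each point of such a configuration is moved by at most $\delta$, the result lies in $\fB(\Gamma',\nu+2)$, where $\Gamma'$ is $\Gamma$ enlarged by $1$ on all sides.

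\begin{prop}\label{chains}
Fix $\nu$, $j$ and $\rho$. If $\Gamma$ has side at most $\kappa^\rho$ and $\fB=\fB(\Gamma,\nu)$, then $(N^*_\Gamma)^j\1_\fB$ and $N_\Gamma^j\1_\fB\nabla_\Gamma$ are negligible.
\end{prop}

\begin{proof}
By the Cauchy--Schwarz inequality and Proposition~\ref{numbers} it suffices to treat $j=0$. We begin with $\1_\fB$. If $r_0=0$, a configuration in $\fB$ has at least $c\kappa$ points in some unit cube of $\Gamma$, and Proposition~\ref{numbers} applies.

Let $r_0>0$, so that the $N_u$ are uniformly bounded on allowed configurations. Let $\zeta(t):=\min\{1,(2-t)_+\}$. For fixed $n$ put
\[
g(Y,X):=\max_{i\leq n}\dist(y_i,X)-r_0,\qquad F_{\bu,\eps}:=\chi_\bu\,\zeta(g/\eps),\qquad q(\eps):=\sup_\bu\|a_{F_{\bu,\eps}}\|_E^2\leq C_n .
\]
We have $|\nabla g|^2\leq2$ and $|\zeta'(g/\eps)|\leq\zeta(g/2\eps)$. Further, $|\nabla\chi_\bu|^2$ is at most $C_n$ times the sum of $\chi_{\bu'}^2$ over the tuples $\bu'$ neighboring $\bu$. Hence, for $F=F_{\bu,\eps}$,
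\[ \|a_{|\nabla F|}\xi\|^2\leq4\eps^{-2}q(2\eps)+C_nq(\eps). \]

As a function of one variable $y_i$, the vector $a_F\xi$ vanishes outside the shells $r_0\leq|y_i-x|\leq r_0+2\eps$, $x\in X$. A unit cube meets a bounded number of these. Each shell occupies a fraction at most $C/h$ of any box of side $h\eps$. Choose $h$, depending only on $d$ and $r_0$, so that for small $\eps$ the shells occupy at most half of every such box. The Poincar\'e inequality in these boxes, summed over $i$, gives
\[ \|\nabla_Ya_F\xi\|^2\geq cn\eps^{-2}\|a_F\xi\|^2, \]
with $c>0$ \emph{independent of $n$}. Since $\Phi(Y)+W\geq-C_n$, Lemma~\ref{removal} with $\ell=1/\eps$ yields, for $\eps\leq\eps_n$,
\[
q(\eps)\leq\frac{16}{cn}\,q(2\eps)+C_ne^{-\beta_0/\eps}.
\]
Given $m$, choose $n$ with $16/(cn)\leq2^{-m-1}$. Iteration then shows $q(\eps)=O(\eps^m)$.

For large $\kappa$, a configuration in $\fB$ contains a chain of $2n$ distinct points with steps at most $r_0+\nu\delta$. Let $Y$ consist of every second one of them, and let $X$ be the rest of the configuration. Then $g(Y,X)\leq\nu\delta$. Only $O(|\Gamma|)$ tuples $\bu$ are needed to cover all such $Y$, so that $\|\1_\fB\|_E^2=O(|\Gamma|\,q(\nu\delta))$. As $m$ was arbitrary, $\1_\fB$ is negligible.

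For the gradient, with any $r_0\geq0$, apply Lemma~\ref{removal} with $n=1$, $\ell=\kappa$ and $G(Z):=(1-\kappa\dist(Z,\fB))_+$. Here we use the Euclidean distance between tuples of equal length. Both $G$ and $\nabla G$ vanish outside $\fB(\Gamma',\nu+2)$, and $|\nabla G|\leq\kappa$. If $\supp\chi_u$ meets $\Gamma$, then $W\geq-CN_\Gamma^*$ on $\supp F$. By the first part and \eqref{gamma}, $\nabla_Ya_F$ and $a_{|\nabla F|}$ are negligible. Since $G=1$ on $\fB$, summation over these $u$ proves the claim.
\end{proof}

\section{Cutting the gas in two}\label{sec:cut}

We now separate the particles near a cube $Q$ from the others, in such a way that nearly touching particles stay together. To do this smoothly, we first make an approximate measurement of the occupied places near $\partial Q$, and then cut according to its outcome. From now on, $\kappa$ is large and $\Lambda$ contains all cubes in which the operators we construct are localized.

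Consider the grid $(\delta/d)\Z^d$. Every point of $\R^d$ is within $\delta/2$ of a grid point. Fix a smooth $\varphi:\R^d\to[0,1]$ which equals $1$ on the unit ball and is supported in the ball of radius $2$. Fix a smooth $\theta:\R\to[0,\pi/2]$ which equals $0$ on $(-\infty,\frac12]$ and $\pi/2$ on $[1,\infty)$. For a grid point $c$, a finite set $\fC$ of grid points, and $\sigma\subseteq\fC$, put
\[
\theta_c(Z):=\theta\Big(\sum_i\varphi\big(\kappa(z_i-c)\big)\Big),\qquad
f_\sigma:=\prod_{c\in\sigma}\sin\theta_c\prod_{c\in\fC\setminus\sigma}\cos\theta_c .
\]
The vector $(f_\sigma)_\sigma$ is a tensor product of unit vectors in $\R^2$, each orthogonal to its derivatives. Hence
\begin{equation}\label{unit}
\sum_\sigma f_\sigma^2=1,\qquad\sum_\sigma|\nabla f_\sigma|^2=\sum_{c\in\fC}|\nabla\theta_c|^2 .
\end{equation}
If $Z\in\supp f_\sigma$, then
\begin{itemize}
\item[(M1)] every $c\in\sigma$ is within $2\delta$ of a point of $Z$, and
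\item[(M2)] every $c\in\fC$ at distance less than $\delta$ from a point of $Z$ belongs to $\sigma$.
\end{itemize}
Join two elements of $\sigma$ if their distance is at most $r_0+3\delta$. We call $\sigma$ \emph{tame} if all components of this graph have diameter at most $\kappa$. If $\dist(z,\sigma)<\delta$, then the elements of $\sigma$ at distance less than $\delta$ from $z$ lie in one component, and we call its lexicographically first element the \emph{anchor} of $z$. Otherwise the anchor of $z$ is $z$ itself.

\begin{defn}
For a cube $Q$, let $Q^+$ and $Q^-$ be obtained by moving all faces outwards and inwards, respectively, by $4\kappa$. The cube $Q^-$ may be empty. Let $\fC_Q$ be the set of grid points within $3\kappa$ of $\partial Q$, and $\Sigma_Q$ the set of its tame subsets. For $\sigma\in\Sigma_Q$ put
\[
F_\sigma(Y,X):=\begin{cases}f_\sigma(Y,X)&\mbox{if all points of $Y$, and none of $X$, have their anchor in $Q$,}\\ 0&\mbox{otherwise.}\end{cases}
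\]
On $\cE_Q:=\ell^2(\Sigma_Q)\otimes\cH_{Q^+}$ let
\[ K_Q:=\1\otimes(H_{Q^+}+c_Q),\qquad c_Q:=C_0|Q^+|. \]
The \emph{cut} along $Q$ is the map $J=J_Q:\cF(\Lambda)\to\cE_Q\otimes\cF(\Lambda)$ given, for allowed $Y$, by
\[ (J\psi)(\sigma,Y,X):=F_\sigma(Y,X)\psi(Y,X). \]
\end{defn}

If $Q$ has side $O(\kappa)$, then $|\fC_Q|=O(\kappa^{2d})$, so that by \eqref{free}
\begin{equation}\label{trace}
\log\Tr e^{-\beta_0K_Q/8}=O(\kappa^{2d}).
\end{equation}

\begin{lem}\label{cut}
The following assertions hold:
\begin{itemize}
\item[\rm(i)] $F_\sigma$ is smooth. On its support, the points of $Y$ are within $\kappa+\delta$ of $Q$, those of $X$ are within $\kappa+\delta$ of $\R^d\setminus Q$, and $|y-x|>r_0+\delta$ for $y\in Y$, $x\in X$.
\item[\rm(ii)] For each point $z_i$ of $Z$, the sums of $|\nabla_iF_\sigma|^2$ and of $|\Delta_iF_\sigma|^2$ over $\sigma$ and over all splittings of $Z$ are $O(\kappa^2)$ and $O(\kappa^4)$, respectively. They vanish unless $z_i\in Q^+\setminus Q^-$.
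\item[\rm(iii)] $J$ is a contraction localized in $Q^+$, and $J$ and $J^*$ map allowed vectors to allowed vectors. On these, $\1-J^*J$ is multiplication with a function of the points outside $Q^-$, which lies between $0$ and $\1_{\fB(Q^+,7)}$.
\item[\rm(iv)] Let $P$ be localized in $Q^-$ and map allowed vectors to allowed vectors. Then $JP=\hat PJ$ on the allowed vectors in its domain, where $\hat P$ denotes $P$ acting on the factor $\cH_{Q^+}$ of $\cE_Q$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Every point is within $\kappa+\delta$ of its anchor, which locates $Y$ and $X$. Let $z$ be a point of $Z\in\supp f_\sigma$. If $\dist(z,\partial Q)>\kappa+\delta$, then all points near $z$ have their anchor on the same side of $\partial Q$ as $z$. If $\dist(z,\partial Q)\leq2\kappa$, then $\dist(z,\sigma)<\delta$ by (M2), so the anchor is constant near $z$. Thus $F_\sigma$ is $f_\sigma$ times an indicator which is locally constant near $\supp f_\sigma$, and it is smooth. If $|y-x|\leq r_0+\delta$, then both points are within $2\kappa$ of $\partial Q$. By (M2) they belong to the same component and have the same anchor, which is impossible.

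(ii) For given $Z$ and $\sigma$ only one splitting contributes. Locally, only boundedly many factors of the tensor product $(f_\sigma)_\sigma$ depend on $z_i$.

(iii) By (i), a configuration in $\supp F_\sigma$ is allowed if and only if $Y$ and $X$ are. By \eqref{split}, $J^*J\leq\sum_{\sigma\ {\rm tame}}f_\sigma^2$, with equality on allowed vectors. If $\sigma$ is not tame, then (M1) gives $\supp f_\sigma\subseteq\fB(Q^+,7)$.

(iv) All points in $Q^-$ are assigned to $Y$, and $F_\sigma$ does not depend on them otherwise. So the formula for $J$ acts as the identity on the tensor factor $\cF(Q^-)$.
\end{proof}

\begin{lem}\label{commutator}
On vectors of bounded particle number, $J$ maps the domain of $H$ into that of $K_Q+H$, and $J^*$ maps the latter into the former. The operators
\[ D:=(K_Q+H)J-JH,\qquad D^\dagger:=J^*(K_Q+H)-HJ^* \]
are given by
\begin{align*}
(D\psi)(\sigma,Y,X)&=\big(-2\nabla F_\sigma\cdot\nabla-\Delta F_\sigma+(c_Q-W)F_\sigma\big)\psi(Y,X),\\
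(D^\dagger\Psi)(Z)&=\sum_\sigma\sum_{Y\sqcup X=Z}\pm\big(2\nabla F_\sigma\cdot\nabla+\Delta F_\sigma+(c_Q-W)F_\sigma\big)\Psi(\sigma,Y,X).
\end{align*}
The sign is $+$ for bosons, and that of the reordering for fermions.
\end{lem}

\begin{proof}
Fix the particle number. We have $\Phi(Y,X)=\Phi(Y)+\Phi(X)+W(Y,X)$, and $W$ is bounded on $\supp F_\sigma$ by Lemma~\ref{cut}(i). Hence $J$ and $J^*$ map the two form domains into each other. Evaluate the form of $K_Q+H$ at $(\Psi,J\psi)$, and subtract the form of $H$ at $(J^*\Psi,\psi)$. The result is
\[
\sum_\sigma\iint\Big(\nabla F_\sigma\cdot(\psi\nabla\bar\Psi-\bar\Psi\nabla\psi)+(c_Q-W)F_\sigma\bar\Psi\psi\Big)\,dY\,dX .
\]
Integrating by parts, we can write this as $\la\Psi,D\psi\ra$ and also as $\la D^\dagger\Psi,\psi\ra$. Both $D\psi$ and $D^\dagger\Psi$ are square integrable, so all claims follow.
\end{proof}

Thus the singular part of $V$ does not appear in $D$. Write $W=W_1+W_2$, where $W_1$ contains the pairs with $|y-x|\leq\kappa$. On $\supp F_\sigma$, the function $W_1$ involves only points in $Q^+\setminus Q^-$, and (V1) gives
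\begin{equation}\label{W}
|W_1|\leq C\kappa^{s_0}N_{Q^+}(Y,X)^2,\qquad|W_2|\leq C_m\kappa^{-m}\,|Y|\,N^*_{Q^+}(X)\quad\mbox{for all }m,
\end{equation}
where $|Y|$ is the number of points of $Y$. We next make precise that $D$ is a small perturbation on the energy scale $\lambda$.

\begin{defn}\label{admissible}
Let the auxiliary space $\cE$ be graded by a nonnegative particle number. For $\cE_Q$ this is $|Y|$. An operator $P=P_0\otimes\1$ with values in $\cE\otimes\cF(\Lambda)$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] it is localized in a cube $\Gamma$ of side $O(\kappa)$,
\item[(A2)] it conserves the total particle number, and maps allowed vectors to allowed vectors for all $\Lambda\supseteq\Gamma$,
\item[(A3)] $P_0$ is defined on all $\phi\in\cF(\Gamma)$ with $\nabla\phi\in L^2$, without boundary conditions, and for some number $[P]$,
\[ \|P_0\phi\|^2\leq[P]^2\big(\|\phi\|^2+\lambda^{-1}\|\nabla\phi\|^2\big). \]
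\end{itemize}
We take $[P]$ minimal. It does not increase if $\Gamma$ is enlarged, and $[P]\leq\|P\|$.
\end{defn}

By Proposition~\ref{numbers}, admissible operators satisfy
\begin{equation}\label{size}
\|P\|_E=O([P]).
\end{equation}

\begin{lem}\label{small}
Let $Q$ have side $O(\kappa)$.
\begin{itemize}
\item[\rm(i)] Up to a negligible operator, $D$ is an admissible operator $P$ with $[P]=O(\lambda/\kappa)$.
\item[\rm(ii)] Let $b:\cE_Q\to\cE\otimes\cE_Q$ conserve the particle number, with $\|(K_Q+\lambda)b\|=O(1)$. Up to a negligible operator, $J^*bD-D^\dagger bJ$ is an admissible operator $P$ with $[P]=O(1/\kappa)$.
\item[\rm(iii)] Fix $\kappa$, and let $b$ be a bounded operator on $\cE_Q$ whose range lies in a bounded spectral subspace of $K_Q$. Then $\|J^*bD-D^\dagger bJ\|_E$ is bounded uniformly in $\Lambda$ and the state.
\end{itemize}
\end{lem}

\begin{proof}
Let $D_1$ and $D_1^\dagger$ be given by the formulas of Lemma~\ref{commutator} with $W_1$ in place of $W$. They are localized in $\Gamma=Q^+$. Consider vectors over $\Gamma$ with at most $n$ points in all, not counting those in $\cE$. Lemma~\ref{cut}(ii), \eqref{W}, \eqref{split} and the Cauchy--Schwarz inequality give
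\begin{equation}\label{Dbound}
\begin{split}
\|D_1\phi\|&\leq C\kappa^{s_0+d+2}(1+n)^2(\|\phi\|+\|\nabla\phi\|),\\
\|D_1^\dagger\Psi\|&\leq C\kappa^{s_0+d+2}(1+n)^2(\|\Psi\|+\|\nabla\Psi\|).
\end{split}
\end{equation}
For $\Psi=bJ\phi$, using \eqref{free} and the fact that $b$ commutes with $\nabla_X$, we have
\begin{equation}\label{bbound}
\|\nabla_Y\Psi\|\leq\|K_Q^{1/2}b\|\,\|\phi\|,\qquad
\|\nabla_X\Psi\|\leq\|b\|\big(\|\nabla\phi\|+C\kappa n^{1/2}\|\phi\|\big).
\end{equation}

For (i) and (ii), let $P$ be $D_1$ or $J^*bD_1-D_1^\dagger bJ$, respectively, multiplied on the right by $\1(N_\Gamma\leq\kappa^{d+1})$. As the particle number is conserved, we may estimate each value $n$ of $N_\Gamma$ separately. For $n\leq\kappa^{d+1}$ the prefactor in \eqref{Dbound} is $O(\kappa^{c_1})=O(\lambda^{1/2}/\kappa)$. In (ii) we also have $\|b\|=O(\lambda^{-1})$ and $\|K_Q^{1/2}b\|=O(\lambda^{-1/2})$. The bounds for $[P]$ follow.

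The part with $n>\kappa^{d+1}$ is negligible by \eqref{Dbound}, \eqref{bbound} and \eqref{crowded}. The terms containing $W_2$ are negligible by Proposition~\ref{numbers}, because \eqref{W} gives
\[
\|W_2J\xi\|\leq C_m\kappa^{-m}\|(N_\Gamma^*)^2\xi\|,\qquad\|W_2bJ\xi\|\leq C_m\kappa^{-m}\|K_Qb\|\,\|N_\Gamma^*\xi\|.
\]

In (iii), $|Y|$ is bounded on the range of $b$. So the claim follows from the same estimates and Proposition~\ref{numbers}.
\end{proof}

\section{Local reconstruction of the high energy part}\label{sec:rec}

The operator $K_QJ$ measures the energy of the portion of the gas which has been cut off. It is unbounded, but on $\cS_E$ it agrees to any order with a local operator of norm $O(\lambda)$. The essential point is that the exponent in $\lambda=\kappa^{2c_1+2}$ does not depend on that order.

\begin{thm}\label{reconstruct}
{\rm(Reconstruction Theorem)} Fix an integer $m\geq0$ and $a>0$. Let $Q$ have side $O(\kappa)$, and put $\Pi:=\1(K_Q\leq a\lambda)$ and $\Pi^\perp:=\1-\Pi$. Then there is a bounded admissible operator $T$ with values in $\Pi^\perp\cE_Q\otimes\cF(\Lambda)$, localized in a cube containing $Q$, such that
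\[
\|K_QT\|=O(\lambda/\kappa)\quad\mbox{and}\quad\|K_Q(\Pi^\perp J-T)\|_E=O(\lambda\kappa^{-m-1}).
\]
It does not depend on $\Lambda$, $\beta_0$, $E$ or the state.
\end{thm}

\begin{proof}
Let $(R_m)$ be this statement, for all $a$ and all constants in the bound for the side of $Q$. We prove it together with the following statement, which is likewise meant for all values of the constants.
\begin{itemize}
\item[$(S_m)$] Let $K\geq a\lambda$ be a selfadjoint operator on $\cE$ which commutes with the grading. Let $P$ be admissible with $[P]=O(1)$. Then there is a bounded admissible $B$ such that $\partial_KB$ is defined,
\[ \|KB\|=O(1)\quad\mbox{and}\quad\|\partial_KB-P\|_E=O(\kappa^{-m}). \]
\end{itemize}
The constants do not depend on $\cE$ or $K$. By \eqref{size}, $(S_0)$ holds with $B=0$.

\smallskip
$(S_m)\Rightarrow(R_m)$: Let $K$ be the restriction of $K_Q$ to $\cE:=\Pi^\perp\cE_Q$. Then $\partial_K(\Pi^\perp J)=\Pi^\perp D$. By Lemma~\ref{small}(i) and $(S_m)$ there is a $T$ with
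\[ \|KT\|=O(\lambda/\kappa)\quad\mbox{and}\quad\|\partial_K(\Pi^\perp J-T)\|_E=O(\lambda\kappa^{-m-1}). \]
By \eqref{trace}, $\Tr e^{-\beta_0K/4}\leq\exp(-\beta_0a\lambda/8+O(\kappa^{2d}))$, which decays faster than any power of $\kappa$. Now Proposition~\ref{compare}, applied to $\Pi^\perp J-T$, gives $(R_m)$.

\smallskip
$(R_m)\Rightarrow(S_{m+1})$: Given $K$ and $P$, choose $Q$ of side $O(\kappa)$ such that $P$ is localized in $Q^-$. By Lemma~\ref{cut}(iii), $(\1-J^*J)P=P(\1-J^*J)$, and this is negligible by (A3) and Proposition~\ref{chains}. So, by Lemma~\ref{cut}(iv), $P$ equals $J^*\hat PJ$ up to a negligible operator. From (A3) and \eqref{free} we have
\begin{equation}\label{Phat}
\|\hat P(\1+K_Q/\lambda)^{-1/2}\|=O(1).
\end{equation}
Put $\Pi:=\1(K_Q\leq a\lambda/2)$. We treat $J^*\hat P\Pi^\perp J$ and $J^*\hat P\Pi J$ separately.

For the first of these, take $T$ from $(R_m)$, with $a/2$ in place of $a$. By \eqref{Phat} we have $\|\hat PK_Q^{-1}\Pi^\perp\|=O(1/\lambda)$. Hence
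\begin{equation}\label{high}
\|J^*\hat P\Pi^\perp J-J^*\hat PT\|_E=O(\kappa^{-m-1}),\qquad\|J^*\hat PT\|=O(1/\kappa),
\end{equation}
and $J^*\hat PT$ is admissible.

For the second one, define $b:\cE_Q\to\cE\otimes\cE_Q$ by
\[
b:=\sum_{j\geq0}(K+K_Q)^{-j-1}\hat P\Pi K_Q^j .
\]
As $K+K_Q\geq a\lambda$ and $\|\Pi K_Q\|\leq a\lambda/2$, the series converges, and
\[
\|(K+K_Q)b\|\leq2\|\hat P\Pi\|=O(1),\qquad(K+K_Q)b-bK_Q=\hat P\Pi .
\]
The operator $B_1:=J^*bJ$ is admissible with $\|KB_1\|=O(1)$. Now $K$ commutes with $J^*$, and $b$ commutes with $H$ acting on the last tensor factor. So Lemma~\ref{commutator} shows that $\partial_KB_1$ is defined, and that
\begin{equation}\label{low}
\partial_KB_1=J^*\big((K+K_Q)b-bK_Q\big)J+J^*bD-D^\dagger bJ .
\end{equation}
The first term on the right is $J^*\hat P\Pi J$, and Lemma~\ref{small}(ii) applies to the other two. With \eqref{high} we obtain an admissible $P_1$ such that
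\[
\|P-\partial_KB_1-P_1\|_E=O(\kappa^{-m-1})\quad\mbox{and}\quad[P_1]=O(1/\kappa).
\]
Repeat this step with $\kappa P_1$ in place of $P$, and so on, $m+1$ times in all. We find admissible operators $B=B_1+\dots+B_{m+1}$ and $P_{m+1}$ with
\[
\|KB\|=O(1),\qquad\|P-\partial_KB-P_{m+1}\|_E=O(\kappa^{-m-1}),\qquad[P_{m+1}]=O(\kappa^{-m-1}).
\]
In view of \eqref{size}, this is $(S_{m+1})$.

For fixed $m$ the number of steps does not depend on $\kappa$, and each step enlarges the cubes by $O(\kappa)$. None of the operators we defined involves $\Lambda$, $\beta_0$, $E$ or the state.
\end{proof}

\section{The infinite volume dynamics}\label{sec:dyn}

\subsection{A Hamiltonian with bounded local terms}

Put $R:=\lambda\kappa^{d+2}$ and $\bQ:=\bigcup_{|u|_\infty\leq R}Q_u$. We write $J_u$ and $K_u$ for the objects belonging to $Q_u$, and $\bJ:=J_\bQ$. In this subsection, sums over $u$ run over $|u|_\infty\leq R$ unless indicated otherwise.

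We first remove the configurations with long chains. Let $\Gamma_1$ and $\Gamma_2$ be $\bQ^+$ enlarged by $1$ and $2$. Let $\Theta$ be the indicator of the complement of $\fB(\Gamma_1,9)$, convolved in each point with a standard mollifier of radius $\delta$. Then $\Theta$ is smooth and symmetric, and $0\leq\Theta\leq1$. It vanishes on $\fB(\bQ^+,7)$ and equals $1$ outside $\fB(\Gamma_2,11)$. It depends only on the points in $\Gamma_2$, with $\nabla_i\Theta=O(\kappa)$ and $\Delta_i\Theta=O(\kappa^2)$. By Proposition~\ref{chains},
\begin{equation}\label{theta}
\1-\Theta\quad\mbox{and}\quad[H,\Theta]=-2\nabla\Theta\cdot\nabla-\Delta\Theta\quad\mbox{are negligible.}
\end{equation}

\begin{prop}\label{bounded}
There are selfadjoint, number conserving elements $g_u\in\cA_\loc$ of norm $O(\lambda)$, localized in cubes of side $O(\kappa)$ containing $Q_u$, and there is an operator $H^{\rm out}$ on $\Theta\cD$, such that
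\[
\Big\|\Theta H-\Big(\sum_ug_u+H^{\rm out}\Big)\Theta\Big\|_E=O(1/\kappa)
\]
and
\begin{equation}\label{outside}
\la H^{\rm out}\phi',A\phi\ra=\la\phi',AH^{\rm out}\phi\ra\quad\mbox{for}\quad\phi,\phi'\in\Theta\cD,\ A\in\cA(\bQ^-).
\end{equation}
The $g_u$ do not depend on $\Lambda$, $\beta_0$, $E$ or the state.
\end{prop}

\begin{proof}
{\bf Step 1: A decomposition of $H$.} Let $\fC$ be the set of grid points within $3\kappa$ of $\bQ$. It contains $\fC_\bQ$ and all $\fC_{Q_u}$. We claim that, on $\Theta\cD$,
\begin{equation}\label{ims}
H=\sum_uJ_u^*\big(K_u-c_{Q_u}+\tfrac12W\big)J_u+\bJ^*\big(\1\otimes H+\tfrac12W\big)\bJ-\sum_{c\in\fC}|\nabla\theta_c|^2 .
\end{equation}
All terms are defined by Lemma~\ref{commutator}. So it suffices to compare the integrands of the sesquilinear forms at a configuration $Z\notin\fB(\bQ^+,7)$.

Every $\sigma\subseteq\fC$ with $Z\in\supp f_\sigma$ is tame, by (M1). Let $Y_u$ consist of the points of $Z$ with anchor in $Q_u$, and let $X$ consist of the remaining ones. Let $Q$ be $\bQ$ or one of the $Q_u$. Whether the anchor of a point lies in $Q$ does not change if $\sigma$ is replaced by $\sigma\cap\fC_Q$. This is clear for points farther than $\kappa+\delta$ from $\partial Q$, and the component of any other point lies entirely in $\fC_Q$. Hence the cut along $Q_u$ splits off exactly $Y_u$, and the cut along $\bQ$ leaves exactly $X$.

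The factors of $f_\sigma$ with $c\notin\fC_{Q_u}$ are locally independent of the points of $Y_u$. Those with $c\notin\fC_\bQ$ are locally independent of the points of $X$. By the first identity in \eqref{unit}, we may therefore use $\fC$ in all terms. The kinetic parts of the first two terms of \eqref{ims} then add up to
\[
\sum_\sigma|\nabla(f_\sigma\phi)|^2=|\nabla\phi|^2+|\phi|^2\sum_{c\in\fC}|\nabla\theta_c|^2 .
\]
The particle numbers add up as well. For the potentials we have
\[
\Phi(Z)=\sum_u\big(\Phi(Y_u)+\tfrac12W(Y_u,Z\setminus Y_u)\big)+\Phi(X)+\tfrac12W(Z\setminus X,X).
\]
This proves \eqref{ims}.

\smallskip
{\bf Step 2: The outer part and the multiplication operators.} Put
\begin{align*}
H^{\rm out}&:=\bJ^*\big(\1\otimes H+\tfrac12W_1\big)\bJ-\sum_{c\in\fC\setminus\bQ}|\nabla\theta_c|^2,\\
v_u&:=\Big(J_u^*\big(\tfrac12W_1-c_{Q_u}\big)J_u-\sum_{c\in\fC\cap Q_u}|\nabla\theta_c|^2\Big)\1\big(N_{Q_u^+}\leq\kappa^{d+1}\big).
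\end{align*}
The functions $W_1$ and $\theta_c$ occurring in $H^{\rm out}$ involve only points outside $\bQ^-$, and $\1\otimes H$ commutes with $\hat A$. So \eqref{outside} follows from Lemma~\ref{cut}(iv), applied to $A$ and $A^*$.

Each $v_u$ is a real multiplication operator of norm $O(\kappa^{c_1})$, localized in $Q_u^+$. Put $h_u:=J_u^*K_uJ_u$. By \eqref{W}, \eqref{crowded} and Proposition~\ref{numbers}, the operator
\[ \Big(H-\sum_u(h_u+v_u)-H^{\rm out}\Big)\Theta \]
is negligible.

\smallskip
{\bf Step 3: The local Hamiltonians.} Fix $m$ with $R^d\lambda\leq\kappa^m$. Take $T_u$ from Theorem~\ref{reconstruct} with $Q=Q_u$ and $a=1$, and put $\tilde J_u:=\Pi J_u+T_u$. Then
\[
\|\tilde J_u\|=O(1),\qquad\|K_u\tilde J_u\|=O(\lambda),\qquad\|K_u(J_u-\tilde J_u)\|_E=O(R^{-d}/\kappa).
\]
The operator
\[
\tilde h_u:=J_u^*K_u\tilde J_u+(K_u\tilde J_u)^*J_u-\tilde J_u^*K_u\tilde J_u
\]
is selfadjoint and number conserving, and it has norm $O(\lambda)$. On $\Theta\cD$ it satisfies
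\begin{equation}\label{square}
h_u-\tilde h_u=(J_u-\tilde J_u)^*K_u(J_u-\tilde J_u).
\end{equation}

To deal with $\Theta$, put $K:=K_u+\lambda$. Then
\[ \partial_K\big(J_u(\1-\Theta)\big)=(D+\lambda J_u)(\1-\Theta)-J_u[H,\Theta]. \]
This is negligible by \eqref{W}, \eqref{Dbound} and Proposition~\ref{chains}. Hence $K_uJ_u(\1-\Theta)$ is negligible, by Proposition~\ref{compare} and \eqref{trace}. The same holds for $K_u\tilde J_u(\1-\Theta)$ by \eqref{theta}. Now \eqref{square} gives
\[ \|(h_u-\tilde h_u)\Theta\|_E=O(R^{-d}/\kappa). \]
Let $g_u$ be the compression of $\tilde h_u+v_u$ described in Remark~\ref{compress}. Since $h_u+v_u$ takes allowed values on $\Theta\cD$, compression does not increase the error. Sum over $u$ and use \eqref{theta}.
\end{proof}

We can now define the operators in Theorem~\ref{main}:
\[
H^{(\kappa)}:=\sum_{|u|_\infty\leq R/2}g_u,\qquad\alpha^{(\kappa)}_t(A):=e^{itH^{(\kappa)}}Ae^{-itH^{(\kappa)}} .
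\]
Let $\Gamma_\kappa$ be a cube which contains $\Gamma_2$ and the cubes of all the $g_u$.

We recall the Lieb--Robinson bound (\cite{LR72}; see \cite{NSY18} for fermions). Let $H'$ be a finite sum of bounded, selfadjoint, even operators, each localized in a cube of side at most $\ell$. Suppose that the norms of the terms whose cubes meet any given cube of side $\ell$ add up to at most $v$. Let $A$ be localized in a cube of side $\ell$, and let $B$ be even and localized at sup-distance at least $j\ell$ from this cube. Then
\begin{equation}\label{LR}
\|[e^{itH'}Ae^{-itH'},B]\|\leq2\|A\|\,\|B\|\sum_{k\geq j}\frac{(2v|t|)^k}{k!}.
\end{equation}

\begin{prop}\label{weak}
Fix $A\in\cA_\loc$ and $t\in\R$. For $\Lambda\supseteq\Gamma_\kappa$ and $\xi,\xi'\in\cS_E$ we have, uniformly,
\[ \big\la\xi',\big(\alpha_t^\Lambda(A)-\alpha_t^{(\kappa)}(A)\big)\xi\big\ra=O(1/\kappa). \]
\end{prop}

\begin{proof}
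Put $A_s:=\alpha^{(\kappa)}_{t-s}(A)$, which lies in $\cA(\bQ^-)$ for large $\kappa$. Put $\xi_s:=e^{-isL}\xi$ and $\xi_s':=e^{-isL}\xi'$, and
\[ f(s):=\la\Theta\xi'_s,A_s\Theta\xi_s\ra. \]
By \eqref{theta} it suffices to estimate $f(t)-f(0)$. We differentiate each component of this inner product, and note that the constants $E_k$ cancel. Then we insert Proposition~\ref{bounded} on both sides. The terms with $H^{\rm out}$ cancel by \eqref{outside}. As $\xi_s,\xi_s'\in\cS_E$, integration over $s$ and summation over the components give
\[
|f(t)-f(0)|\leq O(1/\kappa)+|t|\sup_{|t-s|\leq|t|}\ \sum_{R/2<|u|_\infty\leq R}\|[g_u,A_s]\| .
\]
Here \eqref{LR} applies with $\ell=O(\kappa)$, $v=O(\lambda\kappa^d)$ and $j\geq cR/\kappa=c\lambda\kappa^{d+1}$. So the last sum is $O(R^d\lambda2^{-j})$.
\end{proof}

\subsection{The cross property}

Proposition~\ref{weak} concerns only matrix elements between vectors in $\cS_E$. To multiply observables at different times we need the cross property, uniformly in the volume. Below, ``for large $\Lambda$'' means for all $\Lambda$ containing some cube, which may depend on $A$, $E$ and $\eps$.

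\begin{prop}\label{cross}
For $A\in\cA_\loc$, $E\geq1$ and $\eps>0$ there is a constant $C$ such that, for large $\Lambda$,
\[ \|\alpha_t^\Lambda(A)-A\|_E\leq\eps+C|t|\quad\mbox{for all}\quad t\in\R. \]
\end{prop}

\begin{proof}
Let $A\in\cA(\Gamma)$ and $\|A\|\leq1$. Choose $Q$ of side $O(\kappa)$ with $\Gamma\subseteq Q^-$. By Lemma~\ref{cut} we have $A-J^*\hat AJ=A(\1-J^*J)$. By Proposition~\ref{chains} we may fix $\kappa$ so that $\|\1-J^*J\|_E\leq\eps/6$.

For this $\kappa$, Theorem~\ref{reconstruct} bounds $\|K_QJ\|_E$ uniformly in $\Lambda$. So, for sufficiently large $r$, the finite rank projection $\Pi_r:=\1(K_Q\leq r)$ satisfies $\|(\1-\Pi_r)J\|_E\leq\eps/6$. Choose $r'$ such that $b:=\Pi_{r'}\hat A\Pi_r$ is within $\eps/6$ of $\hat A\Pi_r$ in norm. Then $A':=J^*bJ$ satisfies $\|A-A'\|_E\leq\eps/2$.

By \eqref{low} with $K=0$ and Lemma~\ref{small}(iii), $\|[H,A']\|_E\leq C$. Since $\|\cdot\|_E$ is invariant under $\alpha^\Lambda$, we get $\|\alpha_t^\Lambda(A')-A'\|_E\leq C|t|$, and the claim follows.
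\end{proof}

\begin{cor}\label{stable}
Let $A\in\cA_\loc$ with $\|A\|\leq1$, and let $E\geq1$ and $\eps>0$. There is an $E'$ such that, for large $\Lambda$ and all $t$, every vector in $\alpha_t^\Lambda(A)\cS_E$ is within $\eps$ of $\cS_{E'}$.
\end{cor}

\begin{proof}
Let $k_r$ be the Fej\'er kernel, a probability density whose Fourier transform is supported in $[-r,r]$. Put $A_r:=\int k_r(s)\alpha_s^\Lambda(A)\,ds$. Then $\alpha_t^\Lambda(A_r)\cS_E\subseteq\cS_{E+r}$. By Proposition~\ref{cross},
\[ \|A_r-A\|_E\leq\int k_r(s)\min\{2,\eps/2+C|s|\}\,ds, \]
which is at most $\eps$ for large $r$.
\end{proof}

\begin{thm}\label{strict}
For $A\in\cA_\loc$, $t\in\R$ and $E\geq1$, uniformly over all equilibrium states with $\beta\geq\beta_0$,
\[
\lim_{\kappa\to\infty}\ \sup_{\Lambda\supseteq\Gamma_\kappa}\big\|\alpha_t^\Lambda(A)-\alpha_t^{(\kappa)}(A)\big\|_E=0 .
\]
\end{thm}

\begin{proof}
We may assume that $A$ is unitary. For $\xi\in\cS_E$, the vectors $\eta:=\alpha_t^\Lambda(A)\xi$ and $\tilde\eta:=\alpha_t^{(\kappa)}(A)\xi$ have the same norm. Hence $\|\eta-\tilde\eta\|^2=2\Re\la\eta,\eta-\tilde\eta\ra$. By Corollary~\ref{stable} we can replace $\eta$ in the first argument by a vector in $\cS_{E'}$, at the cost of $4\eps$. What remains is $O(1/\kappa)$ by Proposition~\ref{weak}, applied with $E'$.
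\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{sec:limit}

Fix a finite $\beta_0\leq\beta$. Write $\Omega_n$ for the vector representing $\omega_n$, and $\alpha^n:=\alpha^{\Lambda_n}$.

In the proof of Proposition~\ref{cross}, the choices of $\kappa$, $Q$ and $r$ depend on $\Gamma$ and $\eps$, but not on $A\in\cA(\Gamma)$. So, for large $n$, the restriction of $\omega_n$ to $\cA(\Gamma)$ is within $\eps$ in norm of the functional
\[ A\mapsto\la\Pi_rJ\Omega_n,\hat A\,\Pi_rJ\Omega_n\ra. \]
These functionals lie in a bounded subset of a finite dimensional space. Hence the restrictions are relatively compact in norm, and a diagonal argument gives the subsequence. From now on let $\omega_n\to\omega$.

\smallskip
(i), (ii) Let $A_1,\dots,A_k\in\cA_\loc$ be contractions and $t_1,\dots,t_k\in\R$. By repeated use of Corollary~\ref{stable}, for every $\eps>0$ there is an $E$ such that, for large $n$, all vectors
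\[ \alpha^n_{t_{j+1}}(A_{j+1})\cdots\alpha^n_{t_k}(A_k)\Omega_n \]
are within $\eps$ of $\cS_E$. We replace the factors one at a time, starting from the left. Theorem~\ref{strict} then shows that
\begin{equation}\label{products}
\lim_{\kappa\to\infty}\limsup_{n\to\infty}\Big\|\Big(\alpha^n_{t_1}(A_1)\cdots\alpha^n_{t_k}(A_k)-\alpha^{(\kappa)}_{t_1}(A_1)\cdots\alpha^{(\kappa)}_{t_k}(A_k)\Big)\Omega_n\Big\|=0 .
\end{equation}
For $B\in\cA_\loc$ we have $\|B\Omega_n\|\to\|\pi(B)\Omega_\omega\|$. So the case $k=2$, $t_2=0$ shows that $\pi(\alpha_t^{(\kappa)}(A))\pi(B)\Omega_\omega$ is a Cauchy sequence for $A,B\in\cA_\loc$. Hence the strong limit
\[ \pi_t(A):=\lim_{\kappa\to\infty}\pi\big(\alpha_t^{(\kappa)}(A)\big)\in\cM \]
exists. Each $\pi_t$ is a $*$-homomorphism, and $\pi_0=\pi$. By \eqref{products}, the Green's functions in (ii) converge to $\la\Omega_\omega,\pi_{t_1}(A_1)\cdots\pi_{t_k}(A_k)\Omega_\omega\ra$.

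As $\omega_n$ is $\alpha^n$-invariant, it follows that $\la\pi_s(A)\Omega_\omega,\pi_t(B)\Omega_\omega\ra$ depends only on $t-s$. Thus
\[ U_t\pi(A)\Omega_\omega:=\pi_t(A)\Omega_\omega \]
defines isometries with $U_s^*U_t=U_{t-s}$ and $U_0=\1$. In particular $U_s^*=U_{-s}$, so $U$ is a unitary group, and it fixes $\Omega_\omega$. It is strongly continuous by Proposition~\ref{cross}. The multiplicativity of $\pi_t$ gives $U_t\pi(A)U_t^*=\pi_t(A)\in\cM$. Hence $U_t\cM U_t^*\subseteq\cM$ for all $t$, which proves (i) and (ii).

\smallskip
(iii) The KMS condition is equivalent to
\[
\int f(t)\,\omega(A\alpha_t(B))\,dt=\int f(t+i\beta)\,\omega(\alpha_t(B)A)\,dt
\]
for all $A,B$ and all $f$ with Fourier transform in $C_c^\infty(\R)$ (\cite[Prop.~5.3.12]{BR97}). This identity holds for $(\omega_n,\alpha^n)$. By (ii) and dominated convergence, it holds in the limit for $A,B\in\pi(\cA_\loc)$. It extends to $\cM$ by Kaplansky's density theorem.

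\smallskip
(iv) By (ii), the function $t\mapsto\la\pi(A)\Omega_\omega,U_t\pi(A)\Omega_\omega\ra$ is a pointwise limit of Fourier transforms of positive measures on $[0,\infty)$. Hence $H_\omega\geq0$. As $\Omega_\omega$ is cyclic and invariant, $U$ is the inner group of the Borchers--Arveson Theorem, so that $U_t\in\cM$ (\cite[Prop.~8.4.13]{Pe79}).

Let $E_0^{(n)}$ be the ground state energy in $\Lambda_n$. For pure ground states, Proposition~\ref{cross} states that
\[ \big\|(\alpha_t^n(A)-A)\,\1\big(H_{\Lambda_n}\leq E_0^{(n)}+E\big)\big\|\leq\eps+C|t|. \]
Let $f\in C_c^\infty((-\infty,E))$ and $B\in\cA_\loc$. Write $f$ as a Fourier integral and use (ii) to obtain
\begin{align*}
\big\|\big(\alpha_t(\pi(A))-\pi(A)\big)f(H_\omega)\pi(B)\Omega_\omega\big\|
&=\lim_n\big\|(\alpha_t^n(A)-A)f(L)B\Omega_n\big\|\\
&\leq(\eps+C|t|)\,\|f\|_\infty\,\|\pi(B)\Omega_\omega\| .
\end{align*}
Such functions $f$ approximate $x\mapsto e^{-x}$ uniformly on $[0,\infty)$, and $\cA_\loc$ is dense in $\cA$. This proves (iv).\qed

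\section{Examples}

\begin{ex}
(Hard spheres) Let $r_0>0$ and $V(z)=0$ for $|z|>r_0$. The numbers $N_u$ are bounded on allowed configurations, so (V2) holds. Theorem~\ref{main} provides the time evolution of the hard sphere Bose and Fermi gases. There is no restriction on $\mu$ or $\beta$, and the limit state is not required to be unique or to have decaying correlations. So the theorem applies whether or not the gas condenses or crystallizes. For the same reason we may add any bounded, measurable, even, rapidly decreasing tail of either sign, such as a square well.
\end{ex}

\begin{ex}
(Point singularities and jumps) A nonnegative potential which is bounded below by a positive constant near $0$ is superstable. So we may take $r_0=0$ and the screened Coulomb potential $V(z)=e^{-|z|}/|z|$, or the soft sphere potential $V=\1(|z|\leq1)$. In $\R^3$, the Lennard-Jones potential $|z|^{-12}-|z|^{-6}$, cut off sharply at any finite distance, is also superstable (cf.~\cite{Ru70}). It satisfies (V1) with $s_0=12$.
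\end{ex}

\section{Conclusions and Discussion}

We measured operators by their size on vectors with bounded energy transfer from equilibrium, as suggested by the cross property. In these seminorms, the spectrum condition controls the energy of any bounded portion of the gas which is cut off without separating nearly touching particles. By iterating this estimate we recovered the high energy part of such a portion from local data, to any order. This replaced a Hamiltonian with hard cores and singularities by one with bounded local terms, to which the Lieb--Robinson bound applies. As a result, every limit of equilibrium states determines a $W^*$-dynamical system on its own GNS space. At positive temperature, Theorem~\ref{main}(iii) identifies the physical time evolution with the modular group, up to the usual rescaling of time.

The following problems are not settled by our argument.
\begin{itemize}
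\item We used rapid decrease of $V$ to discard $W_2$. The full Lennard-Jones tail would require a version of Theorem~\ref{reconstruct} for operators with polynomial tails. Unscreened Coulomb forces seem to need new ideas.
\item Condition (V2) is classical superstability. It excludes attractive singularities, for which stability depends on the Pauli principle.
\item The radius $R$ was chosen generously. We have not tried to determine the true shape of the light cone of a quantum hard sphere gas.
\item The equilibrium property enters through stationarity and Lemma~\ref{spec}. It would be interesting to find a replacement for this lemma which applies to hard spheres far from equilibrium.
\end{itemize}

\end{document}
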